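# Tight Bounds for Oblivious Routing in Directed Networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** Backbone networks, data centers, and distribution systems often fix their routes before the traffic is known. We study the cost of this commitment in directed networks. An oblivious routing assigns a unit flow to each of $k$ source–sink pairs. Its competitive ratio is the largest factor, over all demands, by which its congestion exceeds the optimum. When all pairs of an $n$-vertex network may communicate, the published bounds on the best ratio are $\Omega(n)$ and $O(n^{5/4}\log n)$. We close this gap. Every network has an oblivious routing with ratio at most $\sqrt k$, and for infinitely many $k$ some network forces a ratio above $\sqrt k-1$. The optimal all-pairs ratio is therefore $\Theta(n)$, and we place its leading constant between $1/2$ and $1/\sqrt2$. With a single sink, the optimal ratio is $(1+o(1))\sqrt n$, which removes a logarithmic gap and identifies the constant. We then replace congestion by the $\ell_p$ norm of the loads. For every $1<p<\infty$, we show that the optimal ratio is $k^{(p-1)/(2p)}$ up to a factor of two, and $\Theta(n^{1-1/p})$ for all pairs.

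## 1. Introduction

Routing decisions in communication and logistics networks are often made long before the demands they serve. Multicommodity flow models assume that the planner sees all demands and then balances them over the network. In practice, demands may change faster than routes can be recomputed, and a sender may know nothing about the traffic of others.

Take an operator who installs, for each origin and destination, a fixed split of traffic over several paths. The same splits must handle a surge between two sites and a moderate load between all sites. If every link can be used in both directions, suitable splits lose only a logarithmic factor in congestion (Räcke 2008). With one-way links or asymmetric capacities, the loss can be polynomial (Azar et al. 2003). We therefore ask: *How much must a planner lose, in the worst directed network, by fixing the routes in advance?*

Formally, the planner is given a capacitated directed graph with $n$ vertices and $k$ source–sink pairs, called commodities. The planner chooses one unit flow per commodity, and an adversary then chooses the demands. We compare the resulting congestion with that of the best flow for those demands. The worst such ratio is the competitive ratio of the routing.

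Hajiaghayi et al. (2007) obtained a ratio of $O(\sqrt k\,n^{1/4}\log n)$, which is $O(n^{5/4}\log n)$ when all pairs are commodities. Ene et al. (2016) raised the all-pairs lower bound to $\Omega(n)$, leaving a polynomial gap. For a single sink, the known bounds are $\Omega(\sqrt n)$ and $O(\sqrt n\log n)$ (Azar et al. 2003, Hajiaghayi et al. 2007).

### Results.

We close both gaps and extend the answer from congestion to every $\ell_p$ norm. Table 1 lists the bounds.

**Table 1.** Worst-case competitive ratios in directed networks.

| Objective | Commodities | Earlier guarantee | Our guarantee | Our impossibility bound |
|---|---|---|---|---|
| Congestion | Any $k$ | $O(\sqrt k\,n^{1/4}\log n)$ | $\sqrt k$ | $(1-o(1))\sqrt k$ |
| Congestion | Single sink | $O(\sqrt n\log n)$ | $\sqrt{n-1}$ | $(1-o(1))\sqrt n$ |
| Congestion | All pairs | $O(n^{5/4}\log n)$ | $(1/\sqrt2+o(1))\,n$ | $(1/2-o(1))\,n$ |
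| $\ell_p$ norm | Any $k$ | – | $k^{(p-1)/(2p)}$ | $(1/2-\varepsilon)\,k^{(p-1)/(2p)}$ |
| $\ell_p$ norm | All pairs | – | $n^{1-1/p}$ | $\Omega(n^{1-1/p})$ |

**Congestion.** The guarantee $\sqrt k$ has no hidden constant and does not depend on the size of the network. It is within an additive one of the best possible bound for infinitely many $k$. It also holds with vertex capacities, so it gives the optimal single-sink ratio $(1+o(1))\sqrt n$ in undirected vertex-capacitated networks as well. For all pairs, we improve on the bound $\sqrt{k}\approx n$: one direction of every pair can be routed with ratio only $O(n^{6/7}\log^{3/2}n)$. All of our congestion guarantees can be attained in polynomial time.

**The $\ell_p$ objectives.** At $p=1$, shortest paths are optimal for every demand. As $p$ grows, the objective puts more weight on the most loaded arcs, and the all-pairs exponent $1-1/p$ rises from zero to one. Undirected networks behave differently, since their ratio is $O(\log n)$ for every $p$ (Englert and Räcke 2009).

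### Technical contributions.

Our routing mixes the optimal flows of finitely many demand scenarios. Each commodity uses its own mixture, in which a scenario is weighted by the *square* of that commodity's demand. This weighting bounds the congestion of any demand by a weighted Euclidean norm. We choose the scenarios to maximize the Nash product of the expected squared demands. The first-order condition then says that every feasible demand has norm at most $\sqrt k$. The proof is short and uses no cuts, so it does not pay for the directed flow-cut gap.

The all-pairs refinement also uses the fact that a sink can forward traffic. A proportionally fair demand ranks the two directions of each pair. Their common capacity forms an undirected virtual network, over which the lower-ranked directions can be spread. For finite $p$, we factor each feasible demand into a vector of $\ell_p$ norm at most one and a profile, and we apply the Nash product to a power of the profiles.

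**Organization of the paper.** After discussing earlier work in Section 2, we set up the model and state the congestion lower bounds in Section 3. Section 4 gives the congestion guarantees, Section 5 treats the $\ell_p$ objectives, and Section 6 lists the remaining questions. Two longer proofs appear in the electronic companion.

## 2. Literature Review

### Oblivious routing in undirected networks.

Valiant and Brebner (1981) introduced routing through a random intermediate vertex, a device that we use in the all-pairs refinement. Räcke (2002, 2008) obtained a polylogarithmic ratio and then the optimal ratio $O(\log n)$ for all undirected edge-capacitated networks. Englert and Räcke (2009) extended this bound to $\ell_p$ norms, and Goranci et al. (2026) attain it with a single electrical routing. These constructions send flow along an edge in either direction, which our model does not permit.

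### Oblivious routing in directed networks.

Azar et al. (2003) show that an optimal oblivious routing for congestion can be computed in polynomial time, and that its ratio can be $\Omega(\sqrt n)$. Our congestion lower bounds generalize their example, in which each source has two bottlenecks to choose from. Ene et al. (2016) prove the $\Omega(n)$ bound and give single-source guarantees for nearly Eulerian graphs. Our $\ell_p$ lower bound uses their network with different capacities.

Hajiaghayi et al. (2007) is the nearest predecessor of our upper bounds. Their factor $n^{1/4}$ is the square root of a bound on the directed flow-cut gap. Substituting the recent bound $n^{1/3+o(1)}$ of Bodwin and Samborska (2026) would still leave $n^{7/6+o(1)}$ for all pairs. No such substitution can reach $O(n)$, because the flow-cut gap is polynomial (Chuzhoy and Khanna 2009).

### Robust optimization and related techniques.

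Goyal et al. (2011) compare fixed and demand-dependent routing in robust network design. For two-stage robust linear programs with a nonnegative first-stage matrix and $k$ uncertain parameters, Bertsimas and Goyal (2012) prove that affine policies are $O(\sqrt k)$-approximate. An affine policy has a constant term and is not itself an oblivious routing. However, their greedy partition of the coordinates can be adapted to give an $O(\sqrt k)$-competitive routing with a larger constant. We have not seen this connection made in the routing literature. We use a different construction, which gives the sharp constant.

The first-order condition of the Nash product is known as proportional fairness (Kelly et al. 1998). Banerjee et al. (2022) obtain an approximate version of it online. Hu et al. (2025) combine such a certificate with Hölder's inequality to control other generalized means, and we use the same pairing in Section 5. Applied to squared demands, the certificate describes an axis-parallel version of the ellipsoid of John (1948). Theorem 2 is thus analogous to the $\sqrt k$ projection bound of Kadec and Snobar (1971). Their linear maps may have negative entries, whereas directed flows must be nonnegative.

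## 3. Model and Preliminaries

We first define routings and their competitive ratio. We then state the limits that apply to every routing and recall the optimality condition behind our upper bounds.

### 3.1. Problem Formulation

#### 3.1.1. Networks and routings.

A network is a directed graph $G=(V,E)$ with $n$ vertices, no loops or parallel arcs, and capacities $c_e>0$. An instance $\mathcal I$ consists of a network and $k$ distinct commodities $(s_i,t_i)$, $i\in[k]$, where $t_i\ne s_i$ is reachable from $s_i$. In a *single-sink* instance, all commodities have the same sink. In an *all-pairs* instance, every reachable ordered pair is a commodity.

A unit flow for commodity $i$ is a random simple path from $s_i$ to $t_i$. We identify it with its load vector $g_i\in\mathbb R_+^E$, where
$$g_i(e)\triangleq \Pr[\text{the path uses } e]/c_e .$$
These vectors form a polytope $\mathcal F_i$ that does not contain zero. A *routing* is a tuple $\mathbf g=(g_1,\dots,g_k)$ with $g_i\in\mathcal F_i$. We may also describe a routing by walks, since shortening a walk to a path increases no load.

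#### 3.1.2. Objective and offline benchmark.

Fix a norm on $\mathbb R^E$ that is *monotone*, meaning that $0\le x\le y$ implies $\|x\|\le\|y\|$. For a demand $\mathbf d\in\mathbb R_+^k$, let
$$\texttt{COST}(\mathbf g,\mathbf d)\triangleq\Bigl\|\sum_{i}d_ig_i\Bigr\|,\qquad \texttt{OPT}(\mathbf d)\triangleq\min_{\mathbf g}\texttt{COST}(\mathbf g,\mathbf d).$$
*Congestion* is the cost under the $\ell_\infty$ norm. The set of *feasible* demands is
$$\mathcal D\triangleq\{\mathbf d\in\mathbb R_+^k:\texttt{OPT}(\mathbf d)\le1\}.$$
The largest feasible demand of commodity $i$ is $f_i\triangleq1/\min_{g\in\mathcal F_i}\|g\|\in(0,\infty)$. The set $\mathcal D$ is compact and is closed under decreasing coordinates. It is also convex, because a convex combination of two multicommodity flows serves the same combination of their demands.

#### 3.1.3. Competitive ratio.

An oblivious planner uses one routing for all demands. By homogeneity, the competitive ratio of $\mathbf g$ is
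$$\operatorname{CR}(\mathbf g)\triangleq\sup_{\mathbf d\neq0}\frac{\texttt{COST}(\mathbf g,\mathbf d)}{\texttt{OPT}(\mathbf d)}=\max_{\mathbf d\in\mathcal D}\texttt{COST}(\mathbf g,\mathbf d).$$
We write $\operatorname{CR}^*(\mathcal I)\triangleq\min_{\mathbf g}\operatorname{CR}(\mathbf g)$. Adding commodities or isolated vertices cannot decrease this value.

**Remark 1.** For congestion, a routing attaining $\operatorname{CR}^*(\mathcal I)$ can be computed in polynomial time (Azar et al. 2003). Indeed, for a fixed routing and a fixed arc, finding the worst feasible demand is a linear program, which serves as a separation oracle. It therefore suffices to prove that good routings exist.

### 3.2. The Limits of Oblivious Routing

A commodity with several alternative bottlenecks must divide its flow among them. The adversary can then pick one bottleneck and activate exactly the commodities that may use it. If their other bottlenecks are all different, the offline planner avoids the collision. Finite geometries make this effect as strong as possible.

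**Theorem 1.** *For congestion, the following hold.*

*(a) If $k=q^2+q+1$ for a prime power $q$, some instance with $k$ commodities has $\operatorname{CR}^*\ge q>\sqrt k-1$. For general $k$, some instance has $\operatorname{CR}^*\ge(1-o(1))\sqrt k$.*

*(b) Some single-sink instance with $n$ vertices has $\operatorname{CR}^*\ge(1-o(1))\sqrt n$. This also holds for undirected networks with vertex capacities.*

*(c) Some all-pairs instance with $n$ vertices has $\operatorname{CR}^*\ge(1/2-o(1))\,n$. The network can be taken to be acyclic or strongly connected.*

Section EC.1 contains the proof.

### 3.3. The Nash Certificate

All of our upper bounds use the following standard fact.

**Lemma 1 (Nash Certificate).** *Let $\mathcal U\subseteq\mathbb R_+^k$ be compact, and suppose that each coordinate is positive at some point of $\mathcal U$. There is a finitely supported distribution on $\mathcal U$ whose mean $\mathbf A$ has positive entries and satisfies*
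$$\sum_{i=1}^k\frac{u_i}{A_i}\le k\qquad\text{for every }\mathbf u\in\mathcal U .$$

*Proof.* Let $\mathbf A$ maximize $\prod_iA_i$ over the convex hull of $\mathcal U$, which is compact. The maximum is positive, and $\mathbf A$ is a finite convex combination of points of $\mathcal U$. For $\mathbf u\in\mathcal U$, the derivative of $\sum_i\log(A_i+\lambda(u_i-A_i))$ at $\lambda=0$ is nonpositive. This derivative equals $\sum_iu_i/A_i-k$. $\square$

## 4. Congestion in Directed Networks

We now construct a routing that matches Theorem 1(a) and (b), and then refine it for all pairs. Sections 4.1 and 4.2 apply to every monotone norm.

### 4.1. The Square-Weighted Routing

A *scenario* is a feasible demand $\mathbf b$ together with a routing $\mathbf g$ that satisfies $\texttt{COST}(\mathbf g,\mathbf b)\le1$. Suppose that a scenario is drawn at random. The natural way to combine the scenario flows is to average them, which gives $g_i$ the weight $b_i$. This bounds the cost of a demand $\mathbf d$ by $\max_id_i/\mathbb E[b_i]$. When $\mathcal D$ is a simplex, that bound is at least $k$ for some feasible $\mathbf d$, whatever the distribution. We instead give $g_i$ the weight $b_i^2$, so each commodity favors the scenarios that carry much of it.

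**Algorithm 1 (Square-Weighted Routing).**

1. Apply Lemma 1 to $\{(b_1^2,\dots,b_k^2):\mathbf b\in\mathcal D\}$. This gives a finitely supported random $\mathbf b\in\mathcal D$ whose moments $A_i\triangleq\mathbb E[b_i^2]>0$ satisfy
$$\sum_{i}d_i^2/A_i\le k\qquad\text{for every }\mathbf d\in\mathcal D.\tag{1}$$
2. For each value of $\mathbf b$, fix a routing $\mathbf g$ with $\texttt{COST}(\mathbf g,\mathbf b)\le1$.
3. Output $\mathbf R=(R_1,\dots,R_k)$, where $R_i\triangleq\mathbb E[b_i^2g_i]/A_i$.

Each $R_i$ is a convex combination of points of $\mathcal F_i$, so $\mathbf R$ is a routing.

### 4.2. Performance Analysis

The weights in Step 3 bound the cost of every demand by a Euclidean norm. The distribution in Step 1 makes this norm small on $\mathcal D$.

#### 4.2.1. Technical lemma.

**Lemma 2.** *For every $\mathbf d\in\mathbb R_+^k$, we have $\texttt{COST}(\mathbf R,\mathbf d)\le\bigl(\sum_id_i^2/A_i\bigr)^{1/2}$.*

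*Proof.* Define the random multipliers $y_i\triangleq d_ib_i/A_i$. Then
$$\sum_id_iR_i=\mathbb E\Bigl[\sum_iy_i\,b_ig_i\Bigr].$$
In every scenario, the vectors $b_ig_i$ are nonnegative and their sum has norm at most one. Monotonicity gives $\|\sum_iy_ib_ig_i\|\le\max_iy_i$. By the triangle inequality and Jensen's inequality,
$$\texttt{COST}(\mathbf R,\mathbf d)\le\mathbb E\bigl[\max_iy_i\bigr]\le\Bigl(\sum_i\mathbb E[y_i^2]\Bigr)^{1/2}.$$
Finally, $\mathbb E[y_i^2]=d_i^2\,\mathbb E[b_i^2]/A_i^2=d_i^2/A_i$. $\square$

#### 4.2.2. Main result.

**Theorem 2.** *For every instance with $k$ commodities and every monotone norm, Algorithm 1 has competitive ratio at most $\sqrt k$.*

*Proof.* For $\mathbf d\in\mathcal D$, Lemma 2 and (1) give $\texttt{COST}(\mathbf R,\mathbf d)\le\sqrt k$. $\square$

The proof uses only that each $\mathcal F_i$ is a compact convex set of nonzero, nonnegative vectors. It therefore also covers undirected networks, vertex capacities, and restrictions on the allowed paths that bind both planners. A single-sink instance has $k\le n-1$, and every instance has $k\le n(n-1)$. Theorem 1 now gives the following.

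**Corollary 1.** *For congestion in directed networks, the optimal worst-case competitive ratio is $(1+o(1))\sqrt k$ for $k$ commodities, $(1+o(1))\sqrt n$ for a single sink, and $\Theta(n)$ for all pairs. The single-sink statement also holds for undirected networks with vertex capacities.*

### 4.3. Refinement for All Pairs

Theorem 2 treats $(s,t)$ and $(t,s)$ as unrelated commodities. We next show that only one of them contributes to the leading term.

Apply Lemma 1 to $\mathcal D$ itself. Since $\mathcal D$ is convex, the mean is a feasible demand $\mathbf w$ with positive entries, and
$$\sum_id_i/w_i\le n^2\qquad\text{for every }\mathbf d\in\mathcal D.\tag{2}$$
Whenever both $(s,t)$ and $(t,s)$ are commodities, call the one with the smaller value of $\mathbf w$ *minor*, breaking ties arbitrarily.

**Proposition 1.** *For congestion, the minor commodities have a routing with competitive ratio $O(n^{6/7}\log^{3/2}n)$.*

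The proof, given in Section EC.2, regards a minor commodity $i$ as an undirected virtual edge of capacity $w_i$. The flow serving $\mathbf w$ supplies this capacity in both directions. We divide the virtual edges of each scale into expanders and a sparse remainder. Traffic within an expander passes through a random intermediate vertex, and Theorem 2 handles the remainder.

**Theorem 3.** *For congestion, every all-pairs instance satisfies*
$$\operatorname{CR}^*(\mathcal I)\le n/\sqrt2+O(n^{6/7}\log^{3/2}n).$$

*Proof.* At most $n(n-1)/2$ commodities are not minor. Route them by Theorem 2, and route the minor commodities by Proposition 1. The restriction of a feasible demand to either group is feasible, so the congestion is at most the sum of the two ratios. $\square$

## 5. Extension to $\ell_p$ Objectives

Congestion depends only on the most loaded arc, whereas total delay depends on all arcs. If arc $e$ has latency $a_ex^{p-1}$ at flow $x$, the total latency is the $p$th power of the $\ell_p$ cost with capacities $c_e=a_e^{-1/p}$. In this section, we fix $1<p<\infty$ and define $\texttt{COST}$, $\texttt{OPT}$, $\mathcal D$, and $f_i$ using the $\ell_p$ norm. Let
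$$\sigma\triangleq\frac{2p}{p-1},\qquad \nu\triangleq\frac{2p}{p+1}.$$
These exponents satisfy
$$1<\nu<p,\qquad \frac1\nu+\frac1\sigma=1,\qquad\frac1\nu=\frac1p+\frac1\sigma.\tag{3}$$

### 5.1. Impossibility Result

We use the network of Ene et al. (2016), with the capacity of its shared arc tuned to $p$.

**Theorem 4.** *For all positive integers $k_1,k_2$ and every $\varepsilon>0$, there is an instance with $k_1$ sources, $k_2$ sinks, $k_1+k_2+2$ vertices, and $k=k_1k_2$ commodities such that*
$$\operatorname{CR}^*(\mathcal I)\ge(1/2-\varepsilon)\,k^{(p-1)/(2p)}.$$

*Proof.* Let $H\triangleq k^{(p-1)/(2p)}$. Join each source to each sink by an arc of capacity one. Add two vertices $u,v$ and an arc $(u,v)$ of capacity $H$. Add arcs of capacity $H/\varepsilon$ from every source to $u$ and from $v$ to every sink. Each source–sink pair then has exactly two paths. Fix a routing, let $x_i$ be the probability that commodity $i$ uses $(u,v)$, and let $\bar x$ be the average of the $x_i$.

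Suppose that $\bar x\ge1/2$, and give every commodity unit demand. The direct arcs show that $\texttt{OPT}\le k^{1/p}$. The routing puts load at least $k/(2H)$ on $(u,v)$. Its ratio is thus at least $k^{1-1/p}/(2H)=H/2$.

Otherwise, some $x_i<1/2$. Give unit demand to this commodity alone. Its direct arc has load above $1/2$, while the path through $(u,v)$ shows that $\texttt{OPT}\le(1+2\varepsilon)/H$. The ratio is at least $H/(2+4\varepsilon)\ge(1/2-\varepsilon)H$. $\square$

### 5.2. Our Routing

In Lemma 2, scaling the flows of a scenario by multipliers $y_i$ costs at most $\max_iy_i$. For finite $p$, this is wasteful when the largest multiplier belongs to a commodity with a small share of the cost. We therefore normalize each commodity by its share.

Call $\mathbf b\in\mathbb R_+^k$ a *profile* if some routing $\mathbf g$ satisfies
$$\Bigl\|\sum_iy_i\,b_ig_i\Bigr\|_p\le\|\mathbf y\|_p\qquad\text{for every }\mathbf y\in\mathbb R_+^k.\tag{4}$$
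Taking $\mathbf y$ to be the unit vector $\mathbf e_i$ shows that $b_i\le f_i$. The pairs $(\mathbf b,\mathbf g)$ satisfying (4) thus form a closed and bounded set, so the set $\mathcal B$ of profiles is compact. It contains $f_i\mathbf e_i$ for each $i$. The next lemma is a change of density of the kind used for subspaces of $L_p$ (Lewis 1978).

**Lemma 3 (Factorization).** *For every $\mathbf d\in\mathcal D$, there are $\mathbf b\in\mathcal B$ and $\mathbf z\in\mathbb R_+^k$ with $\|\mathbf z\|_p\le1$ and $d_i=z_ib_i$ for all $i$.*

*Proof.* Choose $\mathbf g$ so that $F\triangleq\sum_id_ig_i$ has $\|F\|_p\le1$. Define
$$z_i\triangleq\Bigl(\sum_ed_ig_i(e)F(e)^{p-1}\Bigr)^{1/p}.$$
Then $\sum_iz_i^p=\|F\|_p^p\le1$. Let $J\triangleq\{i:d_i>0\}$. For $i\in J$, we have $z_i>0$ because $g_i\ne0$. Set $b_i\triangleq d_i/z_i$ for $i\in J$ and $b_i\triangleq0$ otherwise.

Fix $\mathbf y\in\mathbb R_+^k$ and an arc $e$. The weights $d_ig_i(e)$ sum to $F(e)$, so Hölder's inequality gives
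$$\Bigl(\sum_{i\in J}\frac{y_i}{z_i}\,d_ig_i(e)\Bigr)^p\le F(e)^{p-1}\sum_{i\in J}\Bigl(\frac{y_i}{z_i}\Bigr)^pd_ig_i(e).$$
Summing over $e$ yields $\|\sum_iy_ib_ig_i\|_p^p\le\sum_{i\in J}y_i^p$. Hence (4) holds. $\square$

We now modify Algorithm 1. Apply Lemma 1 to $\{(b_1^\sigma,\dots,b_k^\sigma):\mathbf b\in\mathcal B\}$. This gives a finitely supported random profile $\mathbf b$ whose moments $A_i\triangleq\mathbb E[b_i^\sigma]>0$ satisfy
$$\sum_i(b_i')^\sigma/A_i\le k\qquad\text{for every }\mathbf b'\in\mathcal B.\tag{5}$$
For each value of $\mathbf b$, fix a routing $\mathbf g$ satisfying (4). Output $R_i\triangleq\mathbb E[b_i^\sigma g_i]/A_i\in\mathcal F_i$.

**Theorem 5.** *For every instance with $k$ commodities, this routing has competitive ratio at most $k^{(p-1)/(2p)}$ under the $\ell_p$ norm.*

*Proof.* Fix $\mathbf d\in\mathcal D$.

**Step 1: Bound the cost by a weighted norm.** Let $y_i\triangleq d_ib_i^{\sigma-1}/A_i$, so that $\sum_id_iR_i=\mathbb E[\sum_iy_ib_ig_i]$. Then
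$$\texttt{COST}(\mathbf R,\mathbf d)\le\mathbb E\|\mathbf y\|_p\le\mathbb E\|\mathbf y\|_\nu\le\Bigl(\sum_i\mathbb E[y_i^\nu]\Bigr)^{1/\nu}.$$
The three inequalities use (4), the relation $\nu<p$, and Jensen's inequality, respectively. By (3), $(\sigma-1)\nu=\sigma$ and $1-\nu=-\nu/\sigma$. Therefore
$$\mathbb E[y_i^\nu]=d_i^\nu A_i^{1-\nu}=\bigl(d_iA_i^{-1/\sigma}\bigr)^\nu .$$

**Step 2: Apply the certificate.** By Lemma 3, write $d_i=z_ib_i'$ with $\mathbf b'\in\mathcal B$ and $\|\mathbf z\|_p\le1$. Since $1/\nu=1/p+1/\sigma$, Hölder's inequality and (5) give
$$\Bigl(\sum_i\bigl(z_i\,b_i'A_i^{-1/\sigma}\bigr)^\nu\Bigr)^{1/\nu}\le\|\mathbf z\|_p\Bigl(\sum_i\frac{(b'_i)^\sigma}{A_i}\Bigr)^{1/\sigma}\le k^{1/\sigma}.$$
As $1/\sigma=(p-1)/(2p)$, the theorem follows. $\square$

Theorems 4 and 5 determine the worst-case ratio within a factor of two for every $k$ and $p$. Taking $k_1=k_2=\lfloor n/2\rfloor-1$ gives $\Theta(n^{1-1/p})$ for all pairs. Taking $k_1=n-3$ and $k_2=1$ gives $\Theta(n^{(p-1)/(2p)})$ for a single sink. The hidden constants do not depend on $p$. For linear latencies, the optimal ratio for total latency is thus $\Theta(\sqrt k)$.

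## 6. Conclusion

Fixing routes in advance costs at most a factor of $\sqrt k$ in any network with $k$ commodities, and the constant one cannot be improved. This determines the order $\Theta(n)$ of the all-pairs ratio in directed networks and the asymptotic value $\sqrt n$ of the single-sink ratio. Under the $\ell_p$ norm, the exponent of $k$ falls to $(p-1)/(2p)$.

Two constants remain undetermined. First, the leading constant for all-pairs congestion lies between $1/2$ and $1/\sqrt2$. By Theorem 2, a lower bound above $1/2$ would need many vertices that act as both sources and sinks. Second, our bounds for finite $p$ differ by a factor of two. It would also be useful to compute the scenario distributions directly, since our polynomial-time claim concerns congestion and relies on linear programming.

---

# Electronic Companion

## EC.1. Proof of Theorem 1

The three constructions share one counting argument.

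**Lemma EC.1.** *Suppose that the arcs in a set $M$ have capacity one and all other arcs have capacity $|M|$. Suppose that each commodity $i$ has a set $M_i\subseteq M$ of exactly $r\ge2$ arcs such that*

*(i) every path from $s_i$ to $t_i$ meets $M_i$;*

*(ii) for each $e\in M_i$, some path from $s_i$ to $t_i$ meets $M$ only in $e$;*

*(iii) any two distinct arcs of $M$ lie together in at most one set $M_i$.*

*Then, for congestion, $\operatorname{CR}^*(\mathcal I)\ge(r-1)k/|M|$.*

*Proof.* For $e\in M$, let $\mathbf d^e$ give demand $r-1$ to each commodity with $e\in M_i$ and zero to the others. To serve it, let each such commodity send one unit through each $e'\in M_i\setminus\{e\}$, using the paths in (ii). By (iii), no arc of $M$ is used twice. There are thus at most $|M|$ paths in total, so $\mathbf d^e\in\mathcal D$.

For any routing $\mathbf g$, property (i) gives $\sum_{e\in M_i}g_i(e)\ge1$. Hence
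$$\sum_{e\in M}\sum_id_i^e\,g_i(e)=(r-1)\sum_i\sum_{e\in M_i}g_i(e)\ge(r-1)k.\tag{EC.1}$$
Some $e\in M$ therefore has load at least $(r-1)k/|M|$ under the feasible demand $\mathbf d^e$. $\square$

In each construction below, capacities are assigned as in the lemma. To obtain every size, we take the largest prime $q$ that fits and add commodities or isolated vertices. By the prime number theorem, this loses a factor of $1-o(1)$.

**Part (a).** Take a projective plane of order $q$. It has $k=q^2+q+1$ points and equally many lines. Create a source for each point, a vertex for each line, and one sink. Join each point to the $q+1$ lines through it, and join each line to the sink. Let $M$ consist of the arcs into the sink, and let $M_i$ correspond to the lines through point $i$. Properties (i) and (ii) are immediate, and (iii) holds because two lines share one point. With $r=q+1$ and $|M|=k$, the lemma gives $\operatorname{CR}^*\ge q$. Since $k<(q+1)^2$, this exceeds $\sqrt k-1$.

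**Part (b).** Let $q\ge5$ be prime and $r\triangleq\lfloor\sqrt q\rfloor$. Repeat the construction with the points of $\mathbb F_q^2$, keeping only the $rq$ lines of $r$ fixed slopes. The network has $q^2+rq+1=(1+o(1))q^2$ vertices. With $k=q^2$ and $|M|=rq$, the lemma gives
$$\operatorname{CR}^*\ge(1-1/r)\,q=(1-o(1))\sqrt n .$$

For the undirected version, forget the directions. Give capacity one to the line vertices and capacity $rq$ to the other vertices. Every path from a source first enters a line through that source. The proof of the lemma therefore applies with line vertices in place of the arcs of $M$.

**Part (c).** With $q$ and $r$ as in part (b), take a source copy and a sink copy of the points and lines. Add the following arcs:

- from each source point to its $r$ source lines;
- from each source line to each sink line *of the same slope*;
- from each sink line to its $q$ sink points.

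Let $M$ be the second group, so $|M|=rq^2$. The network is acyclic and has $2q^2+2rq$ vertices.

Consider the $k=q^4$ pairs of a source point and a sink point. Each pair has exactly one path per slope, which defines $M_i$ and gives (i) and (ii). Two arcs of $M$ with the same slope share no commodity. Two arcs with different slopes determine the source point and the sink point as intersections of lines. Thus (iii) holds, and
$$\operatorname{CR}^*\ge(1-1/r)\,q^2=(1/2-o(1))\,n .$$
Making all other reachable pairs commodities cannot lower the ratio.

To make the network strongly connected, add every missing arc with capacity $n^{-4}$. The demands $\mathbf d^e$ remain feasible. It suffices to consider routings with ratio at most $n$. A unit demand on one of the $q^4$ commodities is feasible, so that commodity uses each new arc with probability at most $n^{-3}$. It therefore avoids all new arcs with probability at least $1-1/n$. Hence (EC.1) holds up to a factor of $1-1/n$. $\square$

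## EC.2. Proof of Proposition 1

We use the uniform multicommodity flow theorem in the following form.

**Lemma EC.2 (Leighton and Rao 1999).** *There is an absolute constant $C_0$ with the following property. Suppose that an undirected graph on $N\ge2$ vertices has at least $\varphi|W|(N-|W|)$ edges leaving every vertex set $W$, where $\varphi>0$. Then there are random paths $P_{xy}$ from $x$ to $y$, one for each ordered pair of vertices, such that every edge $a$ satisfies*
$$\sum_{x,y}\Pr[a\in P_{xy}]\le C_0\log N/\varphi .$$

Here $P_{xx}$ is the empty path. Fix a routing $\mathbf h$ with $\|\sum_iw_ih_i\|_\infty\le1$, and set
$$\theta\triangleq n^{8/7},\qquad\Lambda\triangleq n^{11/7},\qquad\Delta\triangleq n^{5/7}.$$
These values satisfy $\theta n^2=\Lambda^2$ and
$$n^2/\theta=\Lambda/\Delta=\sqrt{\Delta n}=n^{6/7}.$$
We split the minor commodities into three groups and route each group separately. None of the choices depends on the demand. Throughout, $\mathbf d\in\mathcal D$ is arbitrary.

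**Step 1: Route the commodities with large maximum flow.** Route each minor commodity with $f_i>\theta w_i$ by a unit flow of congestion $1/f_i$. By (2), these commodities together cause congestion at most
$$\sum_{i:\,f_i>\theta w_i}d_i/f_i\le n^2/\theta=n^{6/7}.$$

**Step 2: Decompose the other commodities.** For $j\in\mathbb Z$, let $X_j$ contain the remaining minor commodities with $2^j\le w_i<2^{j+1}$. From $d_i\le f_i\le\theta w_i$ and (2), we obtain
$$d_i\le2\theta\cdot2^j\quad(i\in X_j),\qquad\qquad\sum_j2^{-j}\sum_{i\in X_j}d_i\le2n^2.\tag{EC.2}$$

At most one direction of each pair is minor, so we may view $X_j$ as a simple undirected graph on $V$. We decompose it by sparse cuts, in the manner of Kannan et al. (2004). Call a vertex set $U$ with $|U|\ge2$ *expanding* if, for every $W\subseteq U$, at least $\Delta\min\{|W|,|U\setminus W|\}$ edges join $W$ to $U\setminus W$. While the current graph has an expanding set $U$, remove the edges inside $U$ and call them a *cluster* with vertex set $U$. Let $Y_j$ be the edges that remain at the end.

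The graph $Y_j$ has no expanding set. We can therefore split $V$ recursively, along cuts that violate the expansion condition, until only singletons remain. At each split, charge $\Delta$ to every vertex on the smaller side. The charges cover the cut edges, and each vertex is charged at most $\log_2n$ times. Hence
$$|Y_j|\le\Delta n\log_2n .$$

**Step 3: Route the sparse remainders.** By Theorem 2, each nonempty $Y_j$ has a routing with ratio at most $\sqrt{|Y_j|}$. This is at most $\rho\triangleq\sqrt{\Delta n\log_2n}$, and it is also at most $n$. The number of scales $j$ may be large, so we modify these routings so that only $O(\log n)$ scales matter on any arc.

For $i\in Y_j$, a demand of $2^j$ on commodity $i$ alone is feasible. Its path therefore uses arc $e$ with probability at most $nc_e2^{-j}$. There are at most $n^2$ arcs. With probability at least $1/2$, the path thus avoids all arcs with $c_e<2^j/(2n^3)$. Condition the path on this event. This at most doubles every load.

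Now fix an arc $e$ and consider three ranges of scales.

- Scales with $2^j>2n^3c_e$ do not use $e$.
- There are $O(\log n)$ scales with $c_e/n^2<2^j\le2n^3c_e$. Each contributes load at most $2\rho$.
- By (EC.2), the scales with $2^j\le c_e/n^2$ have total demand at most $2c_e$. Together they contribute load at most $2$.

The congestion of all remainders is therefore $O(\rho\log n)=O(n^{6/7}\log^{3/2}n)$.

**Step 4: Route the clusters.** Fix a cluster $C\subseteq X_j$ with vertex set $U$. Write $N\triangleq|U|$ and $\tau\triangleq2^j$. Since $\min\{|W|,N-|W|\}\ge|W|(N-|W|)/N$, Lemma EC.2 applies to the cluster with $\varphi=\Delta/N$. Let $P_{xy}$ be the resulting paths.

A single vertex may send more traffic than its cluster edges can carry, so we first disperse such traffic. Call $s\in U$ a *heavy source* of $C$ if some feasible demand, supported on the commodities of $C$ with source $s$, has total value $\Lambda\tau$. For a heavy source, fix such a demand and a flow of congestion at most one that serves it. Dividing this flow by $\Lambda\tau$ gives a random path from $s$ to a vertex of $U$, which we call the *entry path* of $s$. Its congestion is at most $1/(\Lambda\tau)$. By (EC.2), it ends at any given vertex with probability at most $2\theta/\Lambda$.

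If $s$ is not heavy, its entry path is empty. In that case, every feasible demand has total value less than $\Lambda\tau$ on the commodities of $C$ with source $s$, because $\mathcal D$ is closed under decreasing coordinates. Define heavy sinks and *exit paths* symmetrically. The exit path of $t$ starts in $U$ and ends at $t$.

A commodity $(s,t)\in C$ is routed as follows, with all samples independent.

1. Sample the entry path of $s$, which ends at some $x\in U$, and the exit path of $t$, which starts at some $y\in U$.
2. Sample a uniform vertex $v\in U$, and connect $x$ to $y$ by $P_{xv}$ followed by $P_{vy}$.
3. Replace each traversal of a cluster edge, say from $u$ to $u'$, by a path of $G$ sampled from $h_{(u,u')}$.

Both directions of a cluster edge are commodities, so the last step is well defined. The result is a directed walk from $s$ to $t$ in $G$.

**Step 5: Bound the congestion of the clusters.** By (EC.2), the entry and exit paths of all clusters together cause congestion at most
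$$\sum_j\sum_{i\in X_j}\frac{2d_i}{\Lambda2^j}\le\frac{4n^2}{\Lambda}=4n^{3/7}.$$

For the middle parts, return to the fixed cluster $C$. Its total demand is at most $2n^2\tau$ by (EC.2). The traffic whose entry path ends at $x$ comes either from $x$ itself, if $x$ is not heavy, or from heavy sources. Its amount is therefore at most
$$\Lambda\tau+\frac{2\theta}{\Lambda}\cdot2n^2\tau=5\Lambda\tau .$$
The same bound holds for the traffic whose exit path starts at a given vertex. Since $v$ is uniform, each random path $P_{xy}$ carries at most $10\Lambda\tau/N$ units in total. By Lemma EC.2, each edge of $C$ is traversed by at most
$$\frac{10\Lambda\tau}{N}\cdot\frac{C_0N\log N}{\Delta}\le L\tau\ \text{ units},\qquad\text{where } L\triangleq10\,C_0\,n^{6/7}\log n .$$

The minor direction of this edge has $\mathbf w$-value at least $\tau$, and so the other direction does too. Moreover, each unordered pair belongs to at most one cluster over all scales. Consequently, the middle parts of all clusters send at most $Lw_i$ units along each flow $h_i$. Their congestion is at most $L\|\sum_iw_ih_i\|_\infty\le L$.

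Adding the bounds from Steps 1, 3, and 5 gives congestion $O(n^{6/7}\log^{3/2}n)$ for every $\mathbf d\in\mathcal D$. $\square$
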